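\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\begin{document}

\title{Symmetric products and real nodes on algebraic surfaces of every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every degree $m$ and every integer $N$ with $0\le N\le \frac{27}{64}m^3-4m^{8/3}$ we construct an irreducible real surface of degree $m$ whose real singular locus consists of exactly $N$ nodes. The published lower bounds for the number of real nodes have leading term $\frac5{12}m^3$. The starting point is a family of even degree with only real nodes, obtained from a quadric cone and the symmetric cube of a Zolotarev function. In the passage to arbitrary degree, singular points which are not real appear.

\medskip
\noindent\textit{Keywords}: nodal surfaces, real singularities, elliptic functions.
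\end{abstract}

\section{Introduction}

The search for surfaces with many ordinary double points goes back to Cayley's cubic with four nodes and Kummer's quartic with sixteen. The maximum is known only up to degree six. For $m\ge4$, Miyaoka \cite{miy} proved that a surface of degree $m$ in $\PP^3(\mathbf C)$ whose singularities are nodes has at most $\frac49m(m-1)^2$ of them.

In the opposite direction, Chmutov \cite{chm} used folding polynomials and Chebyshev polynomials to obtain $\frac5{12}m^3-O(m^2)$ nodes. Breske, Labs and van Straten \cite{bls} attained the same numbers with real nodes. For $m$ divisible by $3$, Escudero \cite{esc} raised the number of real nodes to
\begin{equation}\label{esc}
E(m)=\binom m2\Big\lfloor\frac m2\Big\rfloor+\Big(1+\frac{m(m-3)}3\Big)\Big\lfloor\frac{m-1}2\Big\rfloor ,
\end{equation}
which again has leading coefficient $\frac5{12}$. Better individual surfaces with real nodes are known in low degree. They include Barth's sextic and decic \cite{bar}, Labs's septic \cite{lab7}, Endrass's octic \cite{end} and Sarti's dodecic \cite{sar}.

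In this article we prove three statements.

\medskip
\noindent\textbf{(A)} \textit{For every $m$ and every integer $N$ with
\begin{equation}\label{range}
0\le N\le \tfrac{27}{64}m^3-4m^{8/3}
\end{equation}
there is a real surface of degree $m$, irreducible over $\mathbf C$, which has exactly $N$ real singular points, all of them nodes.}

\medskip
\noindent\textbf{(B)} \textit{For $m=2n\ge4$ there is a real surface $S_m$ of degree $m$ whose singular points, over $\mathbf C$, are all real nodes. Their number is
\begin{equation}\label{count}
N(m)=3n^3-3n^2+n+\frac{3n-5}{2}\Big\lfloor\frac n2\Big\rfloor\Big\lfloor\frac{n-1}2\Big\rfloor=\tfrac{27}{64}m^3-O(m^2).
\end{equation}}

\noindent\textbf{(C)} \textit{Let $\nu(m)$ be the largest number of real nodes on a real surface of degree $m$ which has a smooth real point and has no real singular points other than nodes. Then $\nu(m)/m^3$ converges. Its limit equals $\sup_m\nu(m)/m^3$ and is at least $\frac{27}{64}$.}
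\medskip

These statements fall short of the natural goal, which is to decide whether real nodal surfaces reach Miyaoka's coefficient $\frac49$. Moreover, the surfaces in (A) are singular along a curve without real points. If all complex singularities are required to be nodes, then (B) improves on \cite{bls,esc} for even $m\ge 8$, but nothing is gained here for odd $m$.

Multiplying singularities by a branched covering is an idea of B.~Segre and Gallarati; see the account in \cite{labA}. Equations of the form ``a product of planes equals a square'', which $S_m$ has, were used in \cite{bar,end}. The rational functions in Section 2 are those of Zolotarev \cite{akh}. Statement (C) is analogous to Bihan's results on the asymptotics of Betti numbers \cite{bih}.

\section{The construction of surfaces with degree $m=2n$}

We regard $\PP^3$ as the space of unordered triples of points of $\PP^1$, through the real map
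\[
\pi:(\PP^1)^3\to\PP^3,\qquad (x,y,z)\mapsto(1:x+y+z:xy+yz+zx:xyz).
\]
Its differential is invertible exactly at the triples of distinct points. A symmetric form of tridegree $(m,m,m)$ is the pull-back by $\pi$ of a unique form of degree $m$. Polynomials in $x,y,z$ will be read as forms of the indicated multidegree, so that the value $\infty$ is allowed.

Let $\tau=0.54368\ldots$ be the real root of $\tau^3+\tau^2+\tau=1$, and put
\[
t=\sqrt{1+\tau^2},\qquad c=\tau+\tau^2=\frac{1-\tau}{\tau},\qquad \kappa=1+\tau-\tau^2 .
\]
Reduction modulo the cubic gives
\begin{equation}\label{id}
\tau^4=2\tau-1,\qquad c^2t^2=1-\tau^4,\qquad t^2-\kappa=\tau^5,\qquad \kappa^2-c^2t^6=\tau^6 .
\end{equation}
With $q(x)=t^2-x^2$ we define the symmetric form of tridegree $(2,2,2)$
\begin{equation}\label{P}
P(x,y,z)=(\kappa+xy+yz+zx)^2-c^2\,q(x)q(y)q(z).
\end{equation}
It is the pull-back by $\pi$ of a quadric cone. The four numbers $\pm1,\pm\tau$ will be called \emph{special}. Note that $q(\pm1)=\tau^2$ and $q(\pm\tau)=1$.

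We need a real rational function $f$ of degree $n\ge2$ with two properties.
\begin{itemize}
\item[(Z1)] All critical points of $f$ are real and simple, and all critical values are special. There are $\alpha=\lfloor (n-1)/2\rfloor$ critical points over each of $1,\tau$, and $\beta=\lfloor n/2\rfloor$ over each of $-1,-\tau$.
\item[(Z2)] Every point of $I=\{x\in\RR:|x|<\tau\text{ or }|x|>1\}\cup\{\infty\}$ has $n$ distinct real preimages.
\end{itemize}

To construct it, let $K,K'$ be the complete elliptic integrals for the modulus $\tau$, and let $\psi(u)=\tau\,\mathrm{cd}(u,\tau)$. This is an even elliptic function of order two with periods $4K$ and $2iK'$. It maps $\RR$ onto $[-\tau,\tau]$ and $\RR+iK'$ onto $\{|x|\ge1\}\cup\{\infty\}$. It ramifies exactly at the half-periods, where
\[
\psi(2lK)=(-1)^l\tau,\qquad \psi(2lK+iK')=(-1)^l\qquad(l\in\ZZ).
\]

Let $\wp$ be the Weierstrass function of the rectangular lattice $4nK\ZZ+2iK'\ZZ$. Then $\psi=f\circ\wp$ for a real rational function $f$ of degree $n$, and $\wp$ takes values in $\RR\cup\{\infty\}$ on $\RR$ and on $\RR+iK'$. Among the ramification points of $\psi$, the function $\wp$ ramifies at those with $n\mid l$. Hence the critical points of $f$ are $\wp(2lK)$ and $\wp(2lK+iK')$ for $1\le l\le n-1$, and they are simple. This gives (Z1). The preimages of $\psi(u)$ under $f$ are the points $\wp(u+4lK)$, which gives (Z2).

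Write $f=g/h$ with coprime real binary forms of degree $n$. The real form
\begin{equation}\label{Ptilde}
\widetilde P(x,y,z)=\big(h(x)h(y)h(z)\big)^2\,P\big(f(x),f(y),f(z)\big)
\end{equation}
is symmetric of tridegree $(2n,2n,2n)$. We define $S_m\subset\PP^3$, for $m=2n$, as the surface of degree $m$ whose equation pulls back to $\widetilde P$.

\section{The singular points of $S_m$ and the number of real nodes}

We first study $P$ through its discriminant in $z$. Put $A=\kappa+xy$, $B=x+y$ and $C=c^2q(x)q(y)$, so that
\[
P=(A+Bz)^2-C(t^2-z^2).
\]
As $t^2-z^2$ is not a square, this quadratic in $z$ could vanish identically only if $A=B=C=0$. That would force $x=-y=\pm t$ and $\kappa=t^2$, contrary to (\ref{id}). Thus $P=0$ is a finite double cover of $\PP^1\times\PP^1$.

One quarter of the discriminant is $\Delta=C(t^2B^2+t^2C-A^2)$. By (\ref{id}),
\begin{equation}\label{Delta}
\Delta(x,y)=-c^2\tau^4\,q(x)q(y)R(x,y),\qquad R=(xy-\tau)^2-t^2(x^2+y^2).
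\end{equation}
Near a ramification point of the double cover, $P$ is a nonzero multiple of $\zeta^2-\Delta(x,y)$, for a suitable third coordinate $\zeta$. As a quadratic in $y$,
\[
R=-q(x)y^2-2\tau xy+\tau^2-t^2x^2
\quad\text{has discriminant}\quad 4t^2(x^2-1)(x^2-\tau^2).
\]
So $R=0$ is a smooth curve, and its projection to the $x$-line is branched exactly over the special numbers. We draw four consequences.

\medskip\noindent
(a) \textit{The surface $P=0$ has twelve singular points, all nodes. They are the permutations of}
\[
(t,-t,\infty),\qquad (t,t,-s),\qquad(-t,-t,s),\qquad s=\frac{2+\tau}{2t}.
\]
Here $s=1.117\ldots$ and $t=1.138\ldots$. The line $x=t$ meets $R=0$ transversally at $y=\infty$ and $y=-s$. The lines $x=-t$ and $y=\pm t$ behave in the same way, by symmetry. Hence the curve $\Delta=0$ has $4+8$ ordinary double points and no other singularities, and $P=0$ has one node over each. The nodes over $(t,-t)$, $(t,t)$ and $(-t,-t)$ are read off from $A+Bz=0$, and their permutations account for all twelve.

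\medskip\noindent
(b) \textit{For special $a$, the curve $P(a,y,z)=0$ has exactly one singular point. It is the ordinary double point $(y_a,y_a)$, where}
\[
y_{\pm1}=\mp1/\tau,\qquad y_{\pm\tau}=\mp\tau^2 .
\]
Indeed, $\Delta(a,y)$ is a nonzero multiple of $q(y)(y-y_a)^2$, with $y_a=-\tau a/q(a)\ne\pm t$. So there is a single singular point, and it is an ordinary double point with $y=y_a$. By symmetry it also has $z=y_a$.

\medskip\noindent
(c) \textit{For special $a$ and $b$, the quadratic $P(a,b,z)$ has no multiple root.} This holds because $b\notin\{\pm t,y_a\}$, so that $\Delta(a,b)\neq0$.

\medskip\noindent
(d) \textit{The zeros of $P$ with three special coordinates are the permutations of}
\[
(1,-1,\tau),\qquad(1,-1,-\tau),\qquad(\tau,\tau,-1),\qquad(-\tau,-\tau,1).
\]
Suppose that $e$ of the three coordinates are $\pm1$, and let $\sigma=xy+yz+zx$. Then $P=0$ means $|\kappa+\sigma|=c\tau^e$. The following table lists all possibilities, with decimals rounded.
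\[
\begin{array}{c|c|l|l}
e&c\tau^e&\sigma&\kappa+\sigma\\ \hline
0&0.839&3\tau^2,\ -\tau^2&2.135,\ 0.952\\
1&1-\tau=0.456&\tau^2+2\tau,\ -\tau^2,\ \tau^2-2\tau&2.631,\ 0.952,\ 1-\tau\\
2&\tau-\tau^2=0.248&1+2\tau,\ 1-2\tau,\ -1&3.335,\ 1.161,\ \tau-\tau^2\\
3&0.135&3,\ -1&4.248,\ 0.248
\end{array}
\]
Equality holds only in the last entry of the row $e=1$ and the last entry of the row $e=2$. These give the stated points.

\medskip
Now take a point $(u_1,u_2,u_3)$ of $\widetilde P=0$, and put $x_i=f(u_i)$. Let $J$ be the set of indices $i$ for which $u_i$ is a critical point of $f$. For $i\in J$ the value $x_i$ is special, and $f=x_i+v_i^2$ in a complex local coordinate $v_i$. For $i\notin J$ the function $f$ is locally invertible.

The point is therefore singular if and only if $\partial_iP(x_1,x_2,x_3)=0$ for all $i\notin J$. In that case the quadratic part of the local equation is the sum of $\sum_{i\in J}(\partial_iP)\,v_i^2$ and the quadratic part of $P$ in the remaining variables. There are four cases.
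\begin{itemize}
\item If $|J|=0$, we are over a point of (a), and we have a node.
\item If $|J|=1$, we are over a permutation of $(a,y_a,y_a)$. This point is not listed in (a), so the derivative of $P$ in the special coordinate is nonzero. By (b) we have a node.
\item By (c), the case $|J|=2$ gives no singular point.
\item If $|J|=3$, we are over a point of (d). All three derivatives of $P$ are nonzero by (c), so we have a node.
\end{itemize}
Thus $\widetilde P=0$ has only nodes. The numbers $\pm t$, $\pm s$, $\infty$, $\pm1/\tau$, $\pm\tau^2$ all lie in $I$. By (Z1) and (Z2), all these nodes have real coordinates.

We pass to the quotient. If $S_m$ is singular at $\pi(u)$, then $\widetilde P=0$ is singular at $u$, and the Hessian of $\widetilde P$ vanishes on the kernel of $d\pi_u$. This Hessian is nondegenerate, so the coordinates of $u$ are distinct and $\pi$ is a local isomorphism at $u$. Consequently the singular points of $S_m$ are real nodes. They correspond to the unordered triples of \emph{distinct} points among the nodes just found.

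Counting these triples for (a), (b) and (d) in turn gives
\[
\Big[n^3+2n\binom n2\Big]+(2n-2)\binom n2+\Big[\alpha\beta(\alpha+\beta)+\beta\binom\alpha2+\alpha\binom\beta2\Big].
\]
Since $\alpha+\beta=n-1$, this sum equals (\ref{count}). This proves (B). The nodes over $(t,-t,\infty)$ are conical, because $\Delta=0$ has two real branches at $(t,-t)$. In particular $S_m$ has smooth real points.

Explicitly, $8N(2n)$ equals $27n^3-35n^2+18n$ for even $n$ and $27n^3-35n^2+21n-5$ for odd $n$. Hence
\begin{equation}\label{low}
N(m)\ge\tfrac{27}{64}m^3-\tfrac{35}{32}m^2 .
\end{equation}
The difference $N(2n)-E(2n)$ is $(n-4)(n^2+3n-6)/24$ for even $n$ and $(n-1)(n^2-9)/24$ for odd $n$. The numbers in \cite{bls} are smaller than the value of (\ref{esc}) for all $m\ge3$. So $S_m$ has more real nodes than the surfaces of \cite{bls,esc} for every even $m\ge8$:
\[
\begin{array}{c|cccccccc}
m&6&8&10&12&14&16&18&24\\ \hline
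\text{\cite{bls,esc}}&59&154&321&581&949&1450&2105&5171\\
N(m)&59&155&325&585&961&1466&2129&5229
\end{array}
\]
For $m\le12$ the surfaces of \cite{bar,end,sar} remain better.

\section{The surfaces with arbitrary degree and a prescribed number of real nodes}

A finite covering of $\PP^3$ can only multiply the degree of a surface. To reach the other degrees we use a rational map which contracts an auxiliary surface to a point, and we discard that component of the pull-back. The result is the following.

\medskip\noindent
\textbf{(D)} \textit{Let $S$ be a real surface of degree $k$ with a smooth real point, whose real singular points are $\mu$ nodes. Let $n$ be even, $j\ge1$ and $r=n-j\ge2$. For every integer $0\le N\le\mu nr^2$ there is a real surface of degree $kn-j$ whose real singular points are exactly $N$ nodes. For $N=\mu nr^2$ it can be chosen with a smooth real point. If $k\ge3$ and all complex singular points of $S$ are nodes, it can be chosen irreducible over $\mathbf C$.}
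\medskip

Choose a smooth real point $p\in S$ which lies on no line joining two real nodes. Take real coordinates $(X_0:X_1:X_2:X_3)$ with $p=(0:0:0:1)$. We may arrange that the real nodes $(1:\xi_i:\eta_i:\zeta_i)$, and one further smooth real point, lie in the open cube $(-1,1)^3$ of the chart $X_0=1$. The equation of $S$ is
\[
F=\sum_{i=1}^kX_3^{k-i}F_i(X_0,X_1,X_2),\qquad \deg F_i=i,\quad F_1\ne0 .
\]

Let $\mathcal V$ be the vector space of tuples $(W,A_0,A_1,A_2,D)$ of forms in $w,x,y,z$ of degrees $j,r,r,r,n$. Let $\mathcal V'$ be the subspace in which $A_0,A_1,A_2$ vanish to order at least two at the point $o$ given by $w=x=y=0$. Each tuple defines a rational map $\phi=(WA_0:WA_1:WA_2:D)$ and a form of degree $kn-j$,
\begin{equation}\label{G}
G=\frac{F(WA_0,WA_1,WA_2,D)}{W}=\sum_{i=1}^kW^{i-1}D^{k-i}F_i(A_0,A_1,A_2).
\end{equation}
We write $A=(A_0,A_1,A_2)$ and $\Gamma=\{W=D=0\}$.

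\medskip\noindent
\textit{The singularities of a general member.} Take a general tuple in $\mathcal V$ or in $\mathcal V'$. By Bertini's theorem, $W=0$ is a smooth surface, $\Gamma$ is a smooth connected curve, and $W=F_1(A)=0$ is a smooth curve. Moreover, $A_0,A_1,A_2,D$ have no common zero, and $W$ and $D$ do not vanish at $o$.

On $W=0$ we have $G=D^{k-1}F_1(A)$. Hence $G=0$ is smooth at its points on $W=0$ outside $\Gamma$.

Let $U=\{W\ne0\}$, with $o$ removed in the case of $\mathcal V'$. For fixed $W$ and a point of $U$, the values of $A_0,A_1,A_2,D$ at that point can be prescribed freely. So evaluation of $\phi$ is a submersion in the point and the parameters together. By generic smoothness, a general $\phi|_U$ is transverse to the smooth part of $S$ and is a local isomorphism at each preimage of a node. Thus the singular points of $G=0$ in $U$ lie over singular points of $S$, and the preimages of nodes are nodes.

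In the case of $\mathcal V'$, the terms of (\ref{G}) with $i\ge2$ vanish to order at least four at $o$. Since $F_1(A)$ is a general form singular at $o$, the point $o$ is a node of $G=0$.

All these conditions hold on a nonempty Zariski open set, and therefore on a dense set of real tuples. Suppose that such a real tuple has $\Gamma(\RR)=\emptyset$. Then the real singular points of $G=0$ are the real preimages in $U$ of the real nodes of $S$, together with $o$ in the case of $\mathcal V'$. All of them are nodes.

\medskip\noindent
\textit{The number of real preimages.} The preimages of the $i$-th real node satisfy
\begin{equation}\label{fib}
A_1=\xi_iA_0,\qquad A_2=\eta_iA_0,\qquad D=\zeta_iWA_0 ,
\end{equation}
and every solution with $WA_0\neq0$ is a preimage. Let $T_l$ denote the Chebyshev polynomial of degree $l$. Consider the tuple obtained by homogenizing
\begin{equation}\label{start}
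\begin{gathered}
W=A_0=1,\qquad A_1=T_r(x),\qquad A_2=T_r(y),\\
D=T_n(z)+\varepsilon(x^n+y^n)+\ell(x,y,z)+\theta .
\end{gathered}
\end{equation}
Here $\varepsilon>0$ is small, $\ell$ is a small general real linear form, and $\theta\ge0$. This tuple lies in $\mathcal V'$. Because $n$ is even, the leading form of $D$ is positive definite, so $\Gamma(\RR)=\emptyset$.

The system (\ref{fib}) has no solution on $w=0$. Its first two equations have $r^2$ simple real solutions $(x,y)$. For each of them the third equation reads
\[
T_n(z)+\ell(0,0,z)=\zeta_i-\varepsilon(x^n+y^n)-\ell(x,y,0)-\theta .
\]
This has $n$ simple real roots for $\theta=0$, and no real root for large $\theta$. The polynomial on the left has $n-1$ simple real critical points with distinct critical values. Hence the number of real roots changes by $2$ each time the right side crosses a critical value.

By the choice of $p$, different nodes give different pairs $(x,y)$. As $\ell$ is general, the crossings therefore take place at distinct values of $\theta$. So the total number of real solutions, summed over all real nodes, moves from $\mu nr^2$ to $0$ in steps of $2$. Every even value in this range is taken at some $\theta$ for which all solutions of (\ref{fib}) are simple.

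Fix such a $\theta$. Under a small real perturbation of (\ref{start}), the solutions stay simple, they keep $WA_0\neq0$, and the number of real ones is unchanged. The condition $\Gamma(\RR)=\emptyset$ also persists. If $N$ is even, we take the value $N$ and perturb to a general tuple of $\mathcal V$. If $N$ is odd, we take the value $N-1$ and perturb to a general tuple of $\mathcal V'$. In both cases $G=0$ has exactly $N$ real singular points, all nodes. For $N=\mu nr^2$ we take $\theta=0$. Then the smooth real point of $S$ in the cube has real preimages, and these are smooth points of $G=0$.

\medskip\noindent
\textit{Irreducibility.} Assume that $k\ge3$ and that $S$ has only nodes. Then $\Gamma$ is the only curve in the singular locus of $G=0$. A general line through $p$ meets $S$ in $k-1$ further distinct points. So, at a general point of $\Gamma$, the right side of (\ref{G}) is a binary form in $W,D$ with $k-1$ distinct factors. That is, $G=0$ has $k-1$ smooth, pairwise transverse sheets along $\Gamma$.

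Suppose $G=G_1G_2$, where $G_i$ has degree $d_i>0$ and multiplicity $e_i$ along $\Gamma$. The curve $G_1=G_2=0$ lies in the singular locus, so it is $\Gamma$, and $e_1,e_2\geq1$. Since $\deg\Gamma=jn$, B\'ezout's theorem gives $d_1d_2=e_1e_2jn$. On the other hand, $W$ does not divide $G$, so intersecting $G_i=0$ with $W=0$ gives $d_i\ge e_in$. Hence $e_1e_2jn\ge e_1e_2n^2$, which contradicts $j<n$. This completes the proof of (D).

\medskip
We can now prove (A). The range (\ref{range}) is empty unless $m^{1/3}>9$, so we assume this. Let $k$ be the largest even integer with $k\le m^{1/3}$. Then $k\ge8$ and $k>\frac79m^{1/3}$. Let $n$ be the least even integer with $kn>m$, and put $j=kn-m$. Then $1\le j\le2k$ and $n>m/k\ge k^2$, so $r=n-j\ge2$ and $2j/n<4m^{-1/3}$.

Apply (D) to $S_k$. By (\ref{low}), it yields every number of real nodes up to
\[
N(k)\,nr^2\ \ge\ \tfrac{27}{64}(kn)^3\Big(1-\frac{70}{27k}\Big)\Big(1-\frac{2j}n\Big)
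\ \ge\ \tfrac{27}{64}m^3\Big(1-\tfrac{22}{3}m^{-1/3}\Big).
\]
The last quantity exceeds $\frac{27}{64}m^3-4m^{8/3}$, and (A) follows.

For (C), B\'ezout's theorem applied to the partial derivatives gives $\nu(m)\le(m-1)^3$, so the supremum is finite. Fix $k$ and a surface with $\nu(k)$ real nodes in the class defining $\nu(k)$. For large $m$ write $m=kn-j$ with $n$ even and $1\le j\le2k$. By (D) we have $\nu(m)\ge\nu(k)\,n(n-2k)^2$, and therefore
\[
\liminf_{m\to\infty}\frac{\nu(m)}{m^3}\ \ge\ \frac{\nu(k)}{k^3}\qquad\text{for every }k .
\]
Thus the limit exists and equals the supremum. By (B) it is at least $\frac{27}{64}$.

\end{document}
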